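\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\lss}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ee}{\mathsf e}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Freely moving particles in a Navier--Stokes flow]{The mean-field limit for freely moving solid particles in a Navier--Stokes flow, with independent initial data}
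\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Vlasov--Navier--Stokes system from the deterministic motion of $N$ rigid balls, of radius and mass of order $1/N$, in a three-dimensional incompressible Navier--Stokes fluid with no-slip boundary conditions. The initial positions and velocities are independent and identically distributed. There is no noise, no cut-off and no separation assumption. With probability tending to one, every Leray weak solution is free of contacts, and the fluid and all but $2\log\log N$ of the balls follow the limiting dynamics up to an error $N^{-1/2+o(1)}$. This holds as long as the limit is smooth and its characteristics have no perfect focus, a condition which is automatic for short times or small velocity gradients. Near-collisions, in which lubrication changes the velocities at order one, have to be taken into account. We show that they are rare by comparing two weak solutions with an accuracy $o(N^{-3/2})$.
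\end{abstract}

\maketitle

\section{Introduction}

The Vlasov--Navier--Stokes system is the standard model of a thin spray. It couples a kinetic equation for the particles to the Navier--Stokes equations through Brinkman's friction force. Desvillettes, Golse and Ricci \cite{DGR}, building on \cite{CM,Al}, obtained this force from the steady flow past $N$ balls of radius $1/N$ with given positions and velocities, at mutual distances at least of order $N^{-1/3}$. They left open the coupling with the motion of the balls, observing that their separation assumption is not known to persist. This paper treats the coupled, unsteady problem.

The problem with given positions is now understood under much weaker assumptions \cite{Hi,CH,GH}. So is the dynamics of particles without inertia in a Stokes flow \cite{Ho,Me}. For particles with inertia in a quasi-static Stokes flow, H\"ofer and Schubert \cite{HS} derived the Vlasov--Stokes equation when the inertia vanishes in the limit. H\"ofer, Mecherbet and Schubert \cite{HMS} treated inertia of order one, for monokinetic data and short times. In these two works the trajectories do not cross, and a lower bound on the distances is propagated. For the unsteady Navier--Stokes equations, Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} obtained Brinkman's force from balls so heavy and slow that they do not move in the limit. The Vlasov--Navier--Stokes system has also been approached from models in which the drag law is postulated and mollified \cite{FLR,GOPR}, and from Boltzmann equations for mixtures \cite{BDGR,LX}.

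Our result differs from these in three ways. The fluid obeys the unsteady Navier--Stokes equations, and every weak solution is allowed. The balls translate and rotate under the exact hydrodynamic stresses, with inertia of order one. The data are independent samples of a density in phase space, so that trajectories cross and no useful lower bound on the distances is available.

Several tools are borrowed. The solenoidal correctors are of the kind used in \cite{DGR}, and the form \eqref{stokeslaw} of Stokes' law appears in \cite{HS}. The test fields in the gap between two balls follow \cite{HT}. The limiting collision law is a version, with tangential friction, of the gluey particle model \cite{Ma,Le}. Sorting pairs by distance and relative velocity is an idea from the theory of Vlasov limits with singular forces \cite{HJ,Gr,FP}. The main new point is the way in which the probability of a near-collision is estimated, in a system which has no Liouville measure and is not known to have unique solutions.

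\section{Presentation of the model and main result}

\subsection{The microscopic model}
A fluid of density and viscosity $1$ fills $\T^3=\R^3/\mathbb Z^3$ outside $N$ homogeneous balls $B_i$ of centre $X_i$ and radius $\ep$. Each ball has mass $m+\frac43\pi\ep^3$, where
\[
m=\frac1N=6\pi\ep .
\]
We put $\cI=\frac25m\ep^2$ and $y_i=x-X_i$. The equations are
\[
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \nabla\cdot u=0\quad\text{outside the balls},\qquad u=V_i+\omega_i\times y_i\quad\text{on }B_i,
\]
together with $\dot X_i=V_i$ and Newton's laws for the force and torque exerted by the fluid. We write $Z_i=(X_i,V_i)$, $X_{ij}=X_i-X_j$, and so on.

A field $\varphi$ is \emph{admissible} if it is solenoidal and equals a rigid motion $\Theta_i+\Xi_i\times y_i$ on each $B_i$. A \emph{test field} is a field in $H^1_tL^2_x\cap L^\infty_tH^1_x$ which is admissible at all times, with $\Theta_i,\Xi_i\in H^1_t$. Put
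\[
(u,\varphi)=\int_{\T^3}u\cdot\varphi+\sum_i\big(mV_i\cdot\Theta_i+\cI\omega_i\cdot\Xi_i\big),
\]
and define $(u,\dot\varphi)$ in the same way with $\partial_t\varphi,\dot\Theta_i,\dot\Xi_i$. A \emph{weak solution} on $[0,T']$ consists of balls which do not touch and an admissible $u\in C_w([0,T'];L^2)\cap L^2(0,T';H^1)$, with $\dot X_i=V_i$, such that for all $s\le t$ and all test fields
\begin{gather}
(u,\varphi)\big|_s^t=\int_s^t\Big[(u,\dot\varphi)+\int(u\otimes u-\nabla u):\nabla\varphi\Big],\label{weak}\\
\tfrac12(u,u)(t)+\int_0^t\|\nabla u\|_2^2\le\tfrac12(u,u)(0).\label{energy}
\end{gather}
These are the usual Leray solutions before the first contact; see \cite{DE,Fe} for their construction. We use neither their existence nor their uniqueness.

Fix a solenoidal $U_0\in C^3(\T^3)$ and a constant $C_0$. A weak solution \emph{has data} $z_i=(x_i,v_i)$, $1\le i\le N$, if $X_i(0)=x_i$ and
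\[
u(0)=v_i\text{ on }B_i,\qquad u(0)=U_0\text{ outside }\textstyle\bigcup_iB(x_i,2\ep),\qquad |u(0)|\le C_0 .
\]
The cut-off of Section \ref{oneball} produces such fields when $C_0$ is large and the balls $B(x_i,2\ep)$ are disjoint.

\subsection{The mean-field limit}
The Vlasov--Navier--Stokes system is
\begin{equation}\label{VNS}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot\big((U-v)f\big)=0,\\
\partial_tU+U\cdot\nabla U-\Delta U+\nabla\Pi=\int(v-U)f\,dv,\qquad\nabla\cdot U=0 .
\end{gathered}
\end{equation}
Let $f_0$ be a bounded, compactly supported probability density on $\T^3\times\R^3$. Let $(f,U)$ solve \eqref{VNS} on $[0,T]$ with data $(f_0,U_0)$, and with $U,\partial_tU,\nabla U,\nabla^2U$ continuous. Its \emph{characteristics} solve $\dot X=V$, $\dot V=U(t,X)-V$. Let $X(s;t,x,v)$ be the position at time $s$ of the characteristic through $(x,v)$ at time $t$. We assume that there is no perfect focus:
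\begin{equation}\label{H}\tag{H}
\text{for $s\ne t$ in $[0,T]$ and all $(x,v)$, $\partial_vX(s;t,x,v)$ is not the zero matrix.}
\end{equation}
Let $\bar Z_i=(\bar X_i,\bar V_i)$ be the characteristic with $\bar Z_i(0)=z_i$.

\begin{thm}\label{main}
There are a constant $C$ and sets $\mathcal G_N$ with $f_0^{\otimes N}(\mathcal G_N)\to1$ with the following property. Let $\alpha>0$, let $N$ be large enough, and let $T'\le T$. Every weak solution on $[0,T']$ with data in $\mathcal G_N$ satisfies:
\begin{enumerate}
\item[(i)] the gaps between the balls remain at least $e^{-CN}$;
\item[(ii)] $\sup_t\|u(t)-U(t)\|_{L^2}\le N^{-1/2+\alpha}$;
\item[(iii)] $\sup_t|Z_i(t)-\bar Z_i(t)|\le N^{-1/2+\alpha}$ for all but at most $2\log\log N$ indices $i$, and $|V_i|\le C$ for all $i$.
\end{enumerate}
In particular, the empirical measure $f_N=\frac1N\sum_i\delta_{Z_i}$ satisfies, in the Wasserstein distance,
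\[
\sup_t\mathcal W_1\big(f_N(t),f(t)\big)\le C\,\mathcal W_1\big(f_N(0),f_0\big)+CN^{-1/2+\alpha}.
\]
\end{thm}

By (i), no contact occurs up to time $T$. Condition \eqref{H} allows caustics: it only requires that nine functions of eight variables have no common zero. It holds if $\int_0^T\|\nabla U\|_\infty dt\le\frac12$. Indeed, for $s>t$, Gronwall's lemma then gives $|(1-e^{t-s})^{-1}\partial_vX-I|\le e^{1/2}-1<1$, and the existence of a perfect focus is symmetric in $s$ and $t$. So the theorem applies to every smooth solution on some time interval. It applies on every bounded interval when $\int_0^\infty\|\nabla U\|_\infty dt\le\frac12$, which is the type of bound used near equilibrium in \cite{HMM}. We use \eqref{H} only to prevent a pair of balls from meeting twice, and we have not been able to remove it.

\section{Method of proof}

About $(Nr)^2$ pairs of characteristics pass within distance $r$ of each other. One therefore expects a bounded number of pairs of balls to come within distance $O(\ep)$ and be deflected. But the balls follow the characteristics only up to fluctuations of size $\ep^{1/2}$, and about $N$ pairs pass at that distance. Stability around the limit cannot tell whether a few of these pairs collide or most of them.

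We compare instead two weak solutions whose data differ for a few balls. If a given ball is in the same relative state at a given time in both, we show that its two initial states are close. The data leading to a prescribed near-collision thus form a small set. A deflected ball misses all the others only if it is located to within $o(\ep^{1/2})$, and for this its impact parameter must be known to within $o(\ep^{3/2})$. We reach the accuracy $\ep^{1.55-o(1)}$.

Section \ref{sec4} constructs an approximate flow along the true trajectories. Section \ref{sec5} defines \emph{good} solutions by a list of a priori bounds. Section \ref{sec6} compares a good solution with its approximate flow, first by energy and then by duality. Section \ref{sec7} compares two good solutions. Section \ref{sec8} deduces that, with high probability, no solution ceases to be good.

We use the scales
\begin{gather*}
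L=\log N,\qquad \La=e^{\sqrt L},\qquad K=\lfloor\log L\rfloor,\\
\ell=L^2\ep\ \ll\ r_0=\La^{10}\ep\ \ll\ r_*=\ep^{0.9}\ \ll\ r_1=\ep^{7/8}\ \ll\ \delta=\La\ep^{1/2},
\end{gather*}
and write $\jb y=|y|+\ell$. Note that $L^C\ll\La$ and $\La^{CK}=N^{o(1)}$. A small parameter $\theta>0$ is fixed until the end of the proof, and $N$ is large depending on $\theta$. We write
\[
A\ls B\ \text{ for }A\le CB,\qquad A\lss B\ \text{ for }A\le L^CB,\qquad A\preceq B\ \text{ for }A\le\La^CB,
\]
where $C$ does not depend on $N$ or $\theta$. Factors $K$ and constants $C_\theta$ are absorbed by $\lss$.

Let $M_0\ge\|U\|_\infty+1$ bound the speeds in the support of $f_0$, and let $M=20M_0$. We only consider characteristics whose speed is at most $3M$ at some time. Fix $t_0>0$ so small that, during a time $t_0$, they move by less than $\frac1{100}$, and the difference of two nearby ones in phase space changes by less than a tenth of its length.

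\section{Explicit formulas for the correctors}\label{sec4}

\subsection{One ball}\label{oneball}
Let $\vartheta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a solenoidal field $g$, put
\[
\cC_{c,r}g\,(c+y)=\curl\Big(\vartheta(|y|/r)\int_0^1s\,g(c+sy)\times y\,ds\Big).
\]
This field is solenoidal, equals $g$ on $B(c,r)$ and vanishes outside $B(c,2r)$. It and its first derivatives obey the same sup bounds as the product of $g$ with a scalar cut-off.

For $2\ep\le R\le\frac18$, define the even matrix field $\phi^R$ by
\[
\phi^R\ee=\curl\big(\vartheta(|y|/R)\,\mathsf f(|y|)\,\ee\times y\big),\qquad \mathsf f(r)=\tfrac12\ \ (r\le\ep),\qquad \mathsf f(r)=\frac{3\ep}{4r}-\frac{\ep^3}{4r^3}\ \ (r\ge\ep).
\]
On $B(0,R)$ this is the Stokes flow of a ball moving with velocity $\ee$. Its traction on the sphere is constant. Hence, for solenoidal $\varphi$,
\begin{equation}\label{stokeslaw}
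\int\nabla(\phi^R\ee):\nabla\varphi=m\Big(\ee\cdot[\varphi]-\int\chi^R\ee\cdot\varphi\Big).
\end{equation}
Here $[\varphi]$ is the mean on $\{|y|=\ep\}$, and $\chi^R$ is supported in $\{R\le|y|\le2R\}$, with $|\nabla^l\chi^R|\ls R^{-3-l}$ and $\int\chi^R=I$. We write $[\,\cdot\,]_i$ for the mean on $\partial B_i$. The flow of a rotating ball is $\rho[\Omega]=\vartheta(8|y|)\min(1,\ep^3/|y|^3)\,\Omega\times y$. If $\varphi$ is solenoidal, and rigid on the ball with angular velocity $\Xi$, then
\begin{equation}\label{torque}
\int\nabla\rho[\Omega]:\nabla\varphi=\tfrac{10}3\cI\,\Omega\cdot\Xi+O(\ep^3|\Omega|\|\varphi\|_1).
\end{equation}

Let $\mathbf P$ be the Leray projector. For $t\le T$, the kernel $\cO_t$ of $e^{t\Delta}\mathbf P$ satisfies the classical bounds $|\nabla^l\cO_t(y)|\ls(|y|+\sqrt t)^{-3-l}$. Such bounds are unchanged in a frame moving with bounded speed. In particular, if $\varrho(t,x)=|x-X(t)|+r$ with $|\dot X|\ls1$ and $r\ge0$, then
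\begin{equation}\label{kernel}
\int|\nabla\cO_{|t-s|}(x-y)|\,\varrho(s,y)^{-2}dy\ls|t-s|^{-1/2}\big(\varrho(t,x)+|t-s|^{1/2}\big)^{-2},
\end{equation}
and the integral of the right side in $s$ is $\ls\varrho(t,x)^{-1}$. Put $\Gamma^R_t=me^{t\Delta}\mathbf P\chi^R$ and $\Psi^R=\phi^{1/8}-\phi^R$. The field $\Psi^R$ is even and vanishes on $B(0,R)$. By \eqref{stokeslaw}, $m\mathbf P\chi^R=-\Delta\Psi^R+m\mathbf P\chi^{1/8}$. Therefore
\begin{equation}\label{Gamma}
\begin{gathered}
\int_0^t\Gamma^R_s\,ds=\Psi^R-e^{t\Delta}\Psi^R+O_{C^2}(\ep),\\
|\nabla^l\Gamma^R_t|\ls\ep(|y|+R+\sqrt t)^{-3-l},\qquad|\nabla^le^{t\Delta}\Psi^R|\ls\ep(|y|+R+\sqrt t)^{-1-l}.
\end{gathered}
\end{equation}
We omit the superscript when $R=\ell$, and write $*$ when $R=r_*$.

\subsection{Two balls}
Consider two unit balls centred at $\pm q/2$, with $2<|q|\le10$. Put $h=|q|-2$, $n=q/|q|$, $\Pi_n=I-n\otimes n$, and write $y=y'+y_3n$. Let $H=h+2-2(1-|y'|^2)^{1/2}$ in the \emph{gap} $\{|y'|<\frac12,\ |y_3|<H/2\}$, and let $H=1$ elsewhere. The \emph{slip} of an admissible field $\varphi\in H^1(B(0,8))$ is
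\[
\sigma[\varphi]=\Theta_+-\Theta_--\tfrac12(\Xi_++\Xi_-)\times q .
\]
The next lemma is proved in the appendix.

\begin{lem}\label{lub}
There is a solenoidal field $\cL_q[\sigma]$, linear in $\sigma\in\R^3$, locally Lipschitz in $(q,y)$, supported in $B(0,8)$ and equal to $\pm\sigma/2$ on the two balls, and there is a matrix $\cR=R_\parallel(h)\,n\otimes n+R_\perp(h)\Pi_n\ge0$ vanishing for $h\ge1$, such that for $|\sigma|\le1$ and admissible $\varphi$:
\begin{enumerate}
\item[(a)] $|\cL_q|\ls H^{-1/2}$ and $|\nabla\cL_q|+|\partial_q\cL_q|+|\cL_q\cdot\nabla\cL_q|\ls H^{-3/2}$;
\item[(b)] $\int\nabla\cL_q[\sigma]:\nabla\varphi=\cR\sigma\cdot\sigma[\varphi]+O(\|\varphi\|_{H^1})$, and the error is $O(|\ee|)$ if $\varphi=\cL_q[\ee]$;
\item[(c)] $\int_h^1R_\parallel=\frac{3\pi}2\log\frac1h+O(1)$ and $R_\perp=\pi\log\frac1h+O(1)$ for $h\le1$;
\item[(d)] $\int H^{-3/2}|\varphi|^p\ls\|\varphi\|_{H^1}^p$ and $\int H^{-2}|\varphi|^p\ls\log(2+\frac1h)\|\varphi\|^p_{H^1}$ for $p=0,1,2$.
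\end{enumerate}
\end{lem}

We next define the limiting collision law. Let $|q|=10$, $q\cdot v\le0$, $A_0=q\times v$ and $\beta=|A_0|/|v|$. If $\beta>2$, put $S(q,v)=v$. If $0<\beta<2$, let $2n$ be the first point of the line $q+sv$ at distance $2$ from the origin. Start from $r=2$, $P=v\cdot n<0$, $A=A_0$, and solve
\begin{equation}\label{gluey}
r'=P_+,\quad P'=\frac{|A|^2}{r^3},\quad n'=\frac{A\times n}{r^2},\quad A'=-\tfrac23P_-\Big(A-\tfrac58r^2\Pi_n(A_0-A)\Big),
\end{equation}
where $P_\pm=\max(\pm P,0)$. The motion is planar, and $A=\lambda A_0$ with $\frac57\le\lambda\le1$. So $P$ vanishes after a finite time. From then on $rn$ moves with constant velocity, which we call $S(q,v)$.

The map $S$ commutes with rotations and is homogeneous of degree one in $v$. On the set
\begin{equation}\label{R1}
\theta\le|v|\le2M,\qquad\theta\le\beta\le10-\theta,\qquad|\beta-2|\ge\theta,
\end{equation}
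it is Lipschitz and $c_\theta\le|S|\le|v|$. On this set the whole passage through $B(0,10)$ takes a bounded time, say at most $M_\theta/2$, and both entry and exit are transversal.

\subsection{The approximate flow}
Consider a weak solution. An \emph{encounter} of the pair $j<k$ is a maximal interval $[s^-,s^+]$ on which $|X_{jk}|\le10\ep$. During an encounter we write $q=X_{jk}/\ep$, and $c$ is the midpoint of the pair. The following construction makes sense as long as the encounters involve disjoint pairs.

Let $d_j$ be the distance from $X_j$ to the nearest other centre, and let $\zeta_j=1-\vartheta(d_j/5\ep)$. Regarding the true positions as given, solve the \emph{reduced system}
\begin{equation}\label{red}
\begin{gathered}
\partial_t\bar u+\bar u\cdot\nabla\bar u-\Delta\bar u+\nabla\bar p=-m\sum_j\chi(y_j)F_j,\qquad\nabla\cdot\bar u=0,\\
F_j=\zeta_j\big([\bar u]_j-W_j\big),\qquad\dot W_j=F_j,\qquad\dot\Omega_j=-\tfrac{10}3\Omega_j,
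\end{gathered}
\end{equation}
with $\bar u(0)=U_0$, $W_j(0)=v_j$, $\Omega_j(0)=0$. During an encounter, put $\sigma=W_{jk}-\Omega_j\times X_{jk}$ and modify the equations as follows: add $-\ep\cR\sigma/m$ to $\dot W_j$, its opposite to $\dot W_k$, and $\ep X_{jk}\times\cR\sigma/2\cI$ to both $\dot\Omega_j$ and $\dot\Omega_k$. Thus $\Omega_j=\Omega_k$.

Given solenoidal fields $g_j$ near each ball and $g_{jk}$ near each pair in an encounter, put
\[
\cC[g_j;g_{jk}]=\sum_j\zeta_j\,\cC_{X_j,\ep}g_j+\sum_{\rm pairs}(1-\zeta_j)\,\cC_{c,6\ep}g_{jk}.
\]
With $\rho_j=\rho[\Omega_j](y_j)$, define
\begin{gather*}
a^0=\bar u+\sum_j\big(\rho_j-\phi(y_j)F_j\big),\qquad E_j=\bar u-F_j-W_j+\sum_{k\ne j}\big(\rho_k-\phi(y_k)F_k\big),\\
\psi=\cC\big[E_j;\ a^0-\tfrac12(W_j+W_k)-\Omega_j\times(x-c)\big],\qquad\cL=\sum_{\rm pairs}(1-\zeta_j)\,\cL_q[\sigma]\Big(\frac{x-c}\ep\Big).
\end{gather*}
The \emph{approximate flow} is $a=a^0-\psi+\cL$. It is solenoidal and equals $W_j+\Omega_j\times y_j$ on $B_j$. We put $b=a-\bar u$ and $w=u-a$.

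\section{Good solutions}\label{sec5}

\subsection{Definitions}
Given a path $X_j$ and a force $F_j$, put
\begin{equation}\label{Gj}
G_j(t,x)=-\int_0^t\Gamma_{t-s}(x-X_j(s))F_j(s)\,ds .
\end{equation}
If $\dot X_j$ and $F_j$ are bounded, then $|\nabla^lG_j|\ls\ep\jb{y_j}^{-1-l}$. Let $\hat G_j$ be this field for the path $\bar X_j$ and the force $U(\bar X_j)-\bar V_j$, multiplied by $1-\vartheta(|x-\bar X_j|/\ep^{1/2})$. The data are \emph{typical} if $|x_i-x_j|>r_0$ for $i\ne j$, and:
\begin{itemize}
\item at each time, each ball of radius $r$ contains $\ls L+Nr^3$ of the points $\bar X_j$;
\item for each characteristic $Z=(X,V)$ and each $r\ge\delta$, the number of $j$ such that $\min_t|\bar X_j-X||\bar Z_j-Z|\le r$ is $\ls Nr^2\log(2+1/r)$;
\item $|\sum_j(\hat G_j-\mathbb E\hat G_j)|\ls L\ep^{1/2}$ on $[0,T]\times\T^3$.
\end{itemize}
Independent data are typical with probability tending to one. Indeed, $N^2r_0^3\to0$, and the three bounds follow from Bernstein's inequality on a grid of polynomial size. For the second, use time steps $r$ and
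\begin{equation}\label{vol}
\big|\{z=(x,v):|z|\le C,\ |x||z|\le Cr\}\big|\ls r^3\log(2+1/r).
\end{equation}
For the third, use $|\hat G_j|\ls\ep^{1/2}$ and $\mathbb E|\hat G_j|^2\ls\ep^2$.

Two characteristics with the same position at time $t$ are \emph{$r$-returning} if they are within distance $r$ at some time $s\in[0,T]$ with $|s-t|\ge t_0/2$. The following consequence of \eqref{H} is proved in the appendix.

\begin{lem}\label{return}
For each $(t,x)$, the pairs of velocities in $B(0,3M)^2$ which give $r$-returning characteristics form a set of measure $\ls r^{1/5}$.
\end{lem}

The \emph{parameters} of an encounter of $j<k$ are $s^-$ and the values of $q$ and $v=V_{jk}$ at that time. Its four \emph{nominal characteristics} pass through $\bar X_k(s^-)$ at time $s^-$. The incoming two have velocities $\bar V_k+\frac12v\pm\frac12v$, and the outgoing two have velocities $\bar V_k+\frac12v\pm\frac12S(q,v)$. The encounter is \emph{regular} if:
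\begin{itemize}
\item[(R1)] its parameters satisfy \eqref{R1};
\item[(R2)] neither the incoming nor the outgoing pair is $\ep^{1/5}$-returning;
\item[(R3)] on $[0,T]$, the positions of its nominal characteristics stay at distance at least $1/\La$ from those of the previous encounters.
\end{itemize}
Encounters are ordered by $s^-$, and ties are broken arbitrarily.

Consider a solution on $[0,\tau]$. A ball is \emph{marked} if it has an encounter with $s^-\le\tau$. Its \emph{guide} $\tilde Z_i$ is $\bar Z_i$ up to time $s^+$, and is the characteristic through $Z_i(s^+)$ afterwards. For an unmarked ball, $\tilde Z_i=\bar Z_i$. A time is \emph{free} for some balls if it lies in no interval $(s^-,s^+]$ of theirs. Put
\[
D_{ij}=\inf_{s\le\tau\ \rm free}|X_{ij}(s)||Z_{ij}(s)|,\qquad D^+_{ij}=\max(D_{ij},r_0),\qquad\kappa_{ij}=\min(\ep/D_{ij},\La^{-3}).
\]
A pair is \emph{close} if $|X_{ij}|<r_0$ at some time, and \emph{tight} if $D_{ij}<r_1$. Close pairs have $D_{ij}\ls r_0$, so they are tight.

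A solution with typical data is \emph{good} on $[0,\tau]$ if the following hold on that interval.
\begin{itemize}
\item[(G1)] There are at most $K$ encounters with $s^-<\tau$. They are regular, involve disjoint pairs, last at most $M_\theta\ep$, and have $h\ge e^{-M/\ep}$.
\item[(G2)] The reduced system has a solution with $\|\bar u-U\|_\infty\le1$. Moreover $|V_i|\le M$, and $|Z_i-\tilde Z_i|\le\delta$ at free times.
\item[(G3)] $D^+_{ij}D^+_{jk}\ge\La^{-1}\ep^{3/2}$ and $D^+_{ij}D^+_{jk}D^+_{kl}\ge\La^{-1}\ep^2$ for distinct indices.
\item[(G4)] At free times, $|Z_{ij}|<\La^{-7}$ implies $|X_{ij}||Z_{ij}|\ge\La^3\ep$.
\item[(G5)] $\sum_{i\ne j}(\ep/D^+_{ij})^2\le\La$ and $\ep^3\int_0^\tau\sum_{i\ne j}|X_{ij}|^{-4}\le\La$.
\item[(G6)] If $|X_{ij}(s)|<r_0$ and $|X_{ij}(s')|<\ep^{1/4}$, then $|s-s'|\le t_0$.
\end{itemize}

\subsection{Distances between the balls}
\begin{lem}\label{geom}
A good solution has the following properties.
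\begin{enumerate}
\item[(a)] Each ball of radius $r$ contains $\ls L+Nr^3$ centres. For each $i$ and $r\ge\delta$, there are $\ls Nr^2\log(2+1/r)$ indices $j$ with $D_{ij}\le r$.
\item[(b)] If $\{i,j\}$ is close, then $\int\ep|X_{ij}|^{-2}+\int|X_{ij}|^{-1}\lss\La^7$. Otherwise $D_{ij}\ge\La^3\ep$ and
\[
\ep\sup|X_{ij}|^{-1}+\ep\!\int\!|X_{ij}|^{-2}\ls\kappa_{ij},\qquad\ep^3\!\int\!|X_{ij}|^{-4}\ls\kappa_{ij}^3,\qquad\int\jb{x(t)}^{-1}dt\ls LD_{ij}^{-1/2}.
\]
The last bound holds for every curve with $|(x,\dot x)-Z_{ij}|\ls\delta$ at free times.
\item[(c)] The tight pairs are disjoint, and there are $\preceq\ep^{-1/4}$ of them. Let $\{i,i'\}$ be tight and $j\ne i,i'$. Then $D_{ij}\succeq\ep^{5/8}$. If $\{i,i'\}$ is close, then $D_{ij}\succeq\ep^{1/2}$; this improves to $D_{ij}\succeq\ep^{1/8}$ if $j$ is in a tight pair, and to $D_{ij}\succeq1$ if $j$ is in a close pair.
\end{enumerate}
\end{lem}

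\begin{proof}
Part (a) follows from typicality and (G2), since at most $2K$ guides differ from the original characteristics. Part (c) follows from (G3) and (G5). The lower bound on $D_{ij}$ in (b) follows from (G4).

On each interval of free times, $|Z_{ij}|$ is comparable to a constant $\nu\gg\delta$, by (G2) and the Lipschitz continuity of the flow. We have $\nu\gtrsim D_{ij}^{1/2}$, and for a close pair $\nu\gtrsim\La^{-7}$ by (G4). On a subinterval of length $t_0$, either $|x|\gtrsim\nu$, or one component of $\dot x$ has constant sign and size $\gtrsim\nu$. So $|x|\le r$ during a time $\ls r/\nu$. Integrating in $r$, and using $\nu\min|X_{ij}|\gtrsim D_{ij}$, gives (b) at free times. An encounter lasts $O_\theta(\ep)$, and by (c) it contributes less than the stated bounds.
\end{proof}

Dyadic summation in (a) gives
\begin{gather}
\ep\sum_j\jb{y_j}^{-1}\ls1,\qquad\ep\sum_{|y_j|\ge r}|y_j|^{-2}\ls1+L\ep r^{-2},\label{sums}\\
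\sum_{j:D_{ij}\le d}\kappa_{ij}\ls d\log(2+1/d)+o(1),\qquad\sum_{j:D_{ij}\ge r}\kappa_{ij}^2\preceq\ep+\ep^2r^{-2}.\label{rows}
\end{gather}

We shall meet nondecreasing functions $x_i,Y_i\ge0$ and numbers $e_i$ such that, for each $d>0$,
\begin{equation}\label{volt}
x_i(t)\le e_i+o(1)Y_i(t)+C\sum_{j:D_{ij}\le d}\kappa_{ij}Y_j(t)+\frac{C_d}N\sum_j\int_0^t\frac{Y_j(s)}{\sqrt{t-s}}\,ds .
\end{equation}
Replace each function $x$ by the number $\sup_te^{-\lambda t}x(t)$, and choose first $d$ small and then $\lambda$ large. By \eqref{rows}, we obtain
\begin{equation}\label{matrix}
x\le e+\cK Y .
\end{equation}
The matrix $\cK$ is symmetric and nonnegative, $\cK_{ii}=o(1)$, $\cK_{ij}\ls\kappa_{ij}$, and its row sums are as small as we wish. Hence so are its norms on $\ell^\infty$ and $\ell^2$. We use \eqref{matrix} as shorthand for \eqref{volt} and for this consequence.

\section{Estimates for one solution}\label{sec6}

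In this section the solution is good on $[0,\tau]$. The terms containing $\cR$ in the reduced system dissipate $|W_j|^2+|W_k|^2+\frac45\ep^2|\Omega_j|^2$. Hence $|W_j|\le M_0$ before an encounter, and $|W_j|,\ep|\Omega_j|\le2M_0$ always. By (G1), $\ep R_\perp\ls1$, so $\ep|\dot\Omega_j|\ls1/\ep$. The normal component $W_{jk}\cdot n$ solves a damped scalar equation with source $O(1/\ep)$ during a time $O_\theta(\ep)$. So $\dot W_j$ and $\ep\dot\Omega_j$ are $O_\theta(1)$ in $L^1_t$.

\subsection{The reduced flow}
Duhamel's formula gives $\bar u=G_0+\sum_{j\ge1}G_j$, with $G_j$ as in \eqref{Gj} and
\[
G_0=e^{t\Delta}U_0-\int_0^t\cO_{t-s}*(\bar u\cdot\nabla\bar u)\,ds .
\]

\begin{lem}\label{reduced}
We have $|\nabla G_0|\ls1$. There is $\varpi(t)\ge1$ with $\|\varpi\|_{L^2}\lss1$ such that, with $\mu_j=\varpi+\ep d_j^{-2}$,
\[
|\partial_t\bar u|+|\dot F_j|\ls\varpi/\ep,\qquad\big|\nabla\big(\bar u+\Psi(y_j)F_j\big)\big|\lss\mu_j\quad\text{on }B(X_j,2\ell).
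\]
\end{lem}

\begin{proof}
By \eqref{kernel}, $\nabla G_j$ contributes $\ls\ep\jb{y_j}^{-1}$ to $\nabla G_0$. So \eqref{sums} and Gronwall's lemma bound $\nabla G_0$. It follows that $|\nabla\bar u|\ls1/\ep$ and $|\dot F_j|\ls\|\partial_t\bar u\|_\infty+1/\ep$.

By Lemma \ref{geom}(a),
\[
\sum_j|\Gamma_s(y_j)|\ls\mathsf k(s):=L\ep(\ell+\sqrt s)^{-3}+s^{-1/4}.
\]
Differentiating Duhamel's formula in time gives
\[
\|\partial_t\bar u(t)\|_\infty\ls\mathsf k(t)+\ep^{-1}+\int_0^t\big(\mathsf k(t-s)+(t-s)^{-1/2}\big)\|\partial_t\bar u(s)\|_\infty\,ds .
\]
The first term of $\mathsf k$ has integral $O(1/L)$, and $\|\mathsf k\|_{L^2}\ls1/\ep$. Young's inequality with an exponential weight gives $\|\partial_t\bar u\|_{L^2L^\infty}\ls1/\ep$.

In \eqref{Gj}, replace $X_j(s),F_j(s)$ by $X_j(t),F_j(t)$ and use \eqref{Gamma}. This gives
\[
\big|\nabla\big(G_j+\Psi(y_j)F_j\big)\big|\ls1+\frac\ep{t+\ell^2}+\ep\int_0^t\frac{|F_j(t)-F_j(s)|}{(t-s+\ell^2)^2}\,ds .
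\]
The right side is bounded by a function independent of $j$ whose $L^2$ norm is $\ls L$. The other $\nabla G_k$ are summed by \eqref{sums}.
\end{proof}

By (G5),
\begin{equation}\label{mu}
\ep^3\int_0^\tau\sum_j\mu_j^2\lss\La\ep^2 .
\end{equation}
Lemma \ref{reduced} gives $|E_j|+\ep|\nabla E_j|\lss\ep\mu_j$ on $B(X_j,2\ep)$. Here we use that $1-\zeta_j$ and the terms $\phi(y_k)$ vanish unless $d_j\ls\ell$, in which case $1\lss\ep\mu_j$. The field $b^0=-\sum_j\phi(y_j)F_j-\psi$ is supported in the balls $B(X_j,2\ell)$, of which at most two overlap. On $B(X_j,2\ell)$,
\begin{equation}\label{bbounds}
\begin{gathered}
|b^0|\ls1,\qquad|\nabla b^0|\lss1/\ep,\qquad|\psi|+\ep|\nabla\psi|\lss\ep\mu_j,\qquad|\partial_tb^0|\lss\varpi/\ep+\mathsf j,\\
|\partial_t\cL|+|\nabla\cL|+|\cL\cdot\nabla\cL|\ls\ep^{-1}H^{-3/2}+\mathsf jH^{-1/2}.
\end{gathered}
\end{equation}
The function $\mathsf j(t)$ comes from $\dot W_j$ and $\dot\Omega_j$. It is present only within distance $12\ep$ of the midpoint of an encounter, and $\|\mathsf j\|_{L^1}\lss1$. Also $|a-\cL|\ls1$.

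\subsection{The energy estimate}
For admissible $\varphi$, put
\[
\Res(\varphi)=(\varphi,\dot a)+\int(a\cdot\nabla a)\cdot\varphi+\int\nabla a:\nabla\varphi .
\]
By \eqref{stokeslaw}, \eqref{torque} and \eqref{red}, the drag terms cancel, and
\begin{equation}\label{res}
\begin{aligned}
\Res(\varphi)={}&\int\partial_tb\cdot\varphi-\int(a\otimes a-\bar u\otimes\bar u):\nabla\varphi+\int\nabla(\cL-\psi):\nabla\varphi\\
&-\ep\sum_{\rm pairs}\cR\sigma\cdot\sigma[\varphi]+O(K\ep^2\|\varphi\|_1).
\end{aligned}
\end{equation}
With $D\varphi$ the symmetric gradient, \eqref{weak} becomes
\begin{equation}\label{diff}
(w,\varphi)\big|_s^t=\int_s^t\Big[(w,\dot\varphi)+\int2(D\varphi)a\cdot w+\int(w\otimes w-\nabla w):\nabla\varphi-\Res(\varphi)\Big].
\end{equation}
Put $\|w\|_*^2=\|\nabla w\|_2^2+(w,w)$. Poincar\'e's inequality near each ball gives
\begin{equation}\label{poinc}
\sum_j\int_{B(X_j,2\ell)}|w|^2\lss\ep^2\|w\|_*^2 .
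\end{equation}
Near an encounter, the rescaled field $w(c+\ep\,\cdot)$ has norm $\ls\ep^{-1/2}\|w\|_*$ in $H^1(B(0,8))$, by Sobolev's inequality.

\begin{prop}\label{en}
$\cE:=\sup_t(w,w)+\int_0^\tau\|w\|_*^2\lss\La\ep^2$.
\end{prop}

\begin{proof}
Combine \eqref{energy} with \eqref{weak} for $\varphi=a$. This gives
\[
\tfrac12(w,w)\big|_0^t+\int_0^t\|\nabla w\|_2^2\le-\int_0^t\!\!\int(w\cdot\nabla a)\cdot w-\int_0^t\Res(w).
\]
Initially $(w,w)\lss N\ep^3$. In the quadratic term, the bounded field $a-\cL$ contributes $\ls\|w\|_2\|\nabla w\|_2$ after an integration by parts. By Lemma \ref{lub}(d), $\cL$ contributes $\lss\ep\|w\|_*^2$.

We estimate \eqref{res}. By \eqref{bbounds} and \eqref{poinc}, the terms involving $b^0$ and $\psi$ are $\lss(\ep^3\sum_j\mu_j^2)^{1/2}\|w\|_*$. The $\rho_j$, whose $L^2$ norms are $\ls\ep^{3/2}$, contribute $\lss\ep^{3/2}\|w\|_*$. The terms with $\mathsf j$ or $\dot\Omega_j$ have time integral $\lss\ep^{3/2}\sup_t\|w\|_2$. The remaining terms involve $\cL$ or $\cR$; we write the convective ones in nonconservative form. By Lemma \ref{lub}(b),(d), they are $\lss\ep^{1/2}\|w\|_*$, and they are present during a total time $\lss\ep$. We conclude by \eqref{mu} and Gronwall's lemma.
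\end{proof}

\subsection{Individual balls and encounters}
\begin{prop}\label{crude}
For all $i$ and at all times, $|V_i-W_i|\lss\La^7\ep$. The bounds on the duration and on $h$ in {\rm(G1)} hold strictly. At the end of an encounter the radial velocity is at least $c_\theta$, and, up to errors $\lss\La^7\ep$,
\[
(V_j+V_k)(s^+)=(V_j+V_k)(s^-),\qquad V_{jk}(s^+)=S(q,v).
\]
\end{prop}

\begin{proof}
Let $\varkappa$ denote a quantity $\lss\La^7\ep$.

\emph{Step 1: free times.} Let $|\ee|=1$ and $\varphi^0=m^{-1}\phi^{1/8}(y_i)\ee$. On an interval of free times for $i$, use in \eqref{diff} the field $\varphi=\varphi^0-\cC[\varphi^0;\varphi^0]$, where the term of index $i$ is omitted from $\cC$. It equals $\ee/m$ on $B_i$. It vanishes on the other balls and wherever $\cL$ is not bounded.

We have $|\nabla\varphi^0|+|\partial_t\varphi^0|\ls|y_i|^{-2}$. Near $B_j$, the first derivatives of the correction are $\ls\ep^{-1}|X_{ij}|^{-1}$. Their squared $L^2L^2$ norm is $\ls\ep\int\sum_j|X_{ij}|^{-2}\lss\La^7$. Also $\|\varphi\|_2\ls1$. By \eqref{stokeslaw}, Hardy's inequality and \eqref{poinc},
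\[
\ee\cdot(V_i-W_i)\big|_s^t+\int_s^t\ee\cdot(V_i-W_i)=-\int_s^t\Res(\varphi)+O\big(L^C\La^{7/2}\cE^{1/2}\big).
\]
By \eqref{bbounds}, the part of the residual located near $B_i$ is $\lss\ep\mu_i$, and the part near $B_j$ is $\lss\ep^2\mu_j|X_{ij}|^{-1}$. The terms with $\rho_j$ or $\mathsf j$ have integral $\lss\ep$. Since $\int\mu_i\lss\La^7$, the Cauchy--Schwarz inequality and \eqref{mu} bound the right side by $\varkappa$. Hence $|V_i-W_i|(t)\ls|V_i-W_i|(s)+\varkappa$. The field $\varphi^0=\rho[\ee](y_i)/m\ep$ obeys the same bounds, and gives the same estimate for $\ep|\omega_i-\Omega_i|$.

\emph{Step 2: the equations of an encounter.} Use the time variable $(t-s^-)/\ep$, and denote its derivative by a prime. Put $v=V_{jk}=q'$, $o=\frac\ep2(\omega_j+\omega_k)$, $\tilde v=v-W_{jk}$ and $\tilde o=o-\ep\Omega_j$. Use in \eqref{diff} the three fields
\[
m^{-1}\cL_q[\ee]\big((x-c)/\ep\big),\qquad(m\ep)^{-1}\cC_{c,6\ep}\big(\ee\times(x-c)\big),\qquad m^{-1}\cC_{c,6\ep}\ee .
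\]
By Lemma \ref{lub} and $\log(1/h)\ls1/\ep$, the fluid terms which are linear in $w$ are $\lss\ep^{-1/2}\|w\|_*$, apart from the term $\cR\ee\cdot\sigma[w]$. The quadratic term is $\ls\|w\|_*^2$, the fluid boundary terms are $\ls\ep^{1/2}\|w\|_2$, and the residual is $\lss1+\ep\varpi+\ep^2\mathsf j$. Since the encounter lasts $O_\theta(\ep)$, we obtain
\begin{gather*}
(\tilde v+e_1)'=-\frac\ep{3\pi}\cR(\tilde v-\tilde o\times q)+e_2,\qquad\big(\tfrac12q\times\tilde v+\tfrac45\tilde o+e_3\big)'=\tfrac12v\times\tilde v+e_4,\\
V_j+V_k-W_j-W_k=O(\varkappa),
\end{gather*}
where $e_1,e_3$ are $O(\varkappa)$ in $L^\infty$ and $e_2,e_4$ are $O(\varkappa)$ in $L^1$.

The only unbounded coefficient is $\ep R_\parallel\ge0$. It relaxes $n\cdot(\tilde v+e_1)$ towards $n\cdot e_1$, so it cannot increase the modulus of this quantity beyond $\sup|e_1|$. Gronwall's lemma gives $|\tilde v|+|\tilde o|=O(\varkappa)$. With Step 1, this proves the first assertion. Adding the reduced equations, we find that $V_j+V_k$ is constant up to $O(\varkappa)$ and that, with $A=q\times v$ and a new $e_2$,
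\begin{equation}\label{pair}
(v+e_1)'=-\frac\ep{3\pi}\cR(v-o\times q)+e_2,\qquad o=\tfrac58(A_0-A)+O(\varkappa).
\end{equation}

\emph{Step 3: the collision law.} Let $r=|q|$ and $\gamma=\frac\ep{3\pi}\int_h^\infty R_\parallel\ge0$. By Lemma \ref{lub}(c), $\frac\ep{3\pi}R_\perp=\frac23\gamma+O(\ep)$. Define $P$ by $P(0)=r'(0)$ and $P'=|A|^2/r^3$. We have $n'=A\times n/r^2$, and the radial and angular parts of \eqref{pair} read
\[
r'=P+\gamma+O(\varkappa),\qquad A=A_0-\tfrac23\int\gamma\Big(A-\tfrac58r^2\Pi_n(A_0-A)\Big)+O(\varkappa).
\]
Since $P\ge-2M_0-o(1)$, the first equation gives $\gamma\le7M_0$. This proves the strict bound on $h$.

When $h\ge\ep$ we have $\gamma\ls\ep L$. So the motion is a free flight, up to $O(\varkappa)$, until the first time $s_1$ at which $h=\ep$. By \eqref{R1}, there is no such time if $\beta>2$. If $\beta<2$, then $s_1$ is within $O(\varkappa)$ of the contact time of the free flight.

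After $s_1$, we have $h'\le P_++O(\varkappa)$ whenever $h\ge\ep$, and $h'\ge P-O(\varkappa)$ always. As $P$ increases and $h>0$, it follows that $h=\int_{s_1}P_++O(\varkappa)$. Hence $\int_{s_1}\gamma=\int_{s_1}P_-+O(\varkappa)$. The factor multiplying $\gamma$ in the equation for $A$ is within $O(\varkappa)$ of a Lipschitz function. An integration by parts therefore allows us to replace $\gamma$ by $P_-$ there. So $(r,P,n,A)$ solves the Lipschitz system \eqref{gluey} in integral form, up to $O(\varkappa)$. Gronwall's lemma and the transversality of the exit finish the proof.
\end{proof}

\subsection{A sharper estimate by duality}
\begin{prop}\label{fine}
Split the indices into sets $\cA$ and $\cB$ so that $D_{ij}\ge r_1/2$ for all $i\in\cA$ and $j\ne i$. Put $Q_i=\sum_j\kappa_{ij}^3$. There are nondecreasing functions $\epsilon_i$, $i\in\cA$, with $\int_0^t|V_i-W_i|\ls\epsilon_i(t)$, such that
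\[
\epsilon\le e+\cK\epsilon\quad\text{on }\cA,\qquad e_i\preceq\ep^{1.55}+\ep Q_i^{1/2}+\ep\sum_{j\in\cB}\kappa_{ij}+\cN_i .
\]
Here $\sum_{i\in\cA}\cN_i^2\preceq\ep^{2.2}$. Moreover, $\cN_i\preceq\ep^{1.55}$ if $d_i\ge3\ep^{2/3}$ on $[0,\tau]$.
\end{prop}

\begin{proof}
Put $p_j=V_j-W_j+m^{-1}\int\phi^*(y_j)^Tw$ and $\epsilon_j(t)=\ep^2+\sup_{s\le t}|p_j(s)|$. Then
\begin{equation}\label{pj}
|p_j-(V_j-W_j)|\ls r_*^{3/2}\|w\|_*.
\end{equation}
Fix $i\in\cA$, $t\le\tau$ and a unit vector $\ee$. No other ball comes within $3r_*$ of $X_i$.

\emph{Step 1: the dual problem.} For $s\le t$, solve
\[
\partial_s\bar\varphi+\Delta\bar\varphi+\mathbf P\big(2(D\bar\varphi)\bar u+\chi^*(y_i)\ee\big)=0,\qquad\bar\varphi(t)=0 .
\]
Put $\varrho=|y_i|+r_*$ and $\hat\varrho=\varrho+\sqrt{t-s}$. We claim that
\begin{equation}\label{dual}
\begin{gathered}
|\bar\varphi|\ls\varrho^{-1},\qquad|\nabla\bar\varphi|\ls\varrho^{-2},\qquad|\partial_s\bar\varphi|\ls\varrho^{-2}+\hat\varrho^{-3},\\
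|\bar\varphi|\ls L+\hat\varrho^{-1}\quad\text{and}\quad|\nabla\bar\varphi|\ls r_*^{-1}+\hat\varrho^{-2}\qquad\text{if }|y_i|\le r_*.
\end{gathered}
\end{equation}
Let $\varphi_1$ be the Duhamel integral of $\chi^*\ee$, and let $\varphi_2$ be that of $\mathsf g=2(D\bar\varphi)\bar u$. Freezing $X_i$ at time $s$ and using \eqref{Gamma}, we get
\[
\varphi_1=m^{-1}\big(\Psi^*-e^{(t-s)\Delta}\Psi^*\big)(y_i)\ee+\varphi_3,
\]
with $|\varphi_3|\ls\log(2+1/\varrho)$ and $|\nabla^l\varphi_3|\ls\varrho^{-l}$ for $l=1,2$. The equation gives $\partial_s\varphi_1=-m^{-1}\Gamma^*_{t-s}\ee+O(\varrho^{-2})$. So $\varphi_1$ satisfies \eqref{dual}.

By \eqref{kernel} and Gronwall's lemma, $|\nabla\bar\varphi|\ls\varrho^{-2}$. The kernel bounds then give $|\varphi_2|\ls\log(2+1/\varrho)$ and $|\nabla\varphi_2|\ls\varrho^{-1}$. They also show that $\nabla\varphi_2$ varies by $\ls\varrho^{-1}(r/\varrho)^{1/2}$ over a distance $r\le\varrho/2$. By the bounds on the $G_j$ and Lemma \ref{geom}(a), $\bar u$ varies by $\ls r+L^{-1}\min(1,r/\ell)$ over that distance. So $\varrho^2\mathsf g$ is bounded and has a local modulus of continuity $\varpi_0(r)\ls(r/\varrho)^{1/2}+L^{-1}\min(1,r/\ell)$, with $\int_0^\varrho\varpi_0(r)\,dr/r\ls1$.

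The kernels of $\nabla^2\cO$ and of the nonlocal part of $\mathbf P$ have mean zero in space. We use this cancellation within parabolic distance $c\varrho$, and the size of $\mathsf g$ beyond it. This gives $|\nabla^2\varphi_2|+|\mathbf P\mathsf g|\ls\varrho^{-2}$, hence $|\partial_s\varphi_2|\ls\varrho^{-2}$. The claim follows.

\emph{Step 2: the test field.} Let $\Theta(s)=\bar\varphi(s,X_i)$, $\varphi^*=m^{-1}\phi^*(y_i)\ee$, and
\[
\varphi=\varphi^*+\bar\varphi-\phi^*(y_i)\Theta-\hat\varphi,\qquad\hat\varphi=\cC\big[\bar\varphi-\bar\varphi(X_j);\ \bar\varphi-\bar\varphi(c)\big].
\]
This test field equals $\ee/m$ on $B_i$ and a constant $\Theta_j$ on each other ball. If $\zeta_j=0$, it is constant on $B(c,6\ep)$. So the terms with $\cR$ vanish, and we may discard $\cL$ on that ball in all terms containing $\nabla\varphi$. In those terms $a$ and $b$ are then bounded.

We insert $\varphi$ in \eqref{diff} on $[0,t]$. At time $t$ we have $(w,\varphi)=\ee\cdot p_i(t)$. The term $\int\chi^*\ee\cdot w$ produced by \eqref{stokeslaw} cancels the one produced by the dual equation. Thus $\ee\cdot\big(p_i(t)+\int_0^t(V_i-W_i)\big)$ is the sum of $-\int_0^t\Res(\varphi)$ and the following five terms.

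(1) The particle terms $m\sum_{j\ne i}\int\dot\Theta_j\cdot(V_j-W_j)$. By \eqref{dual} and Lemma \ref{geom}(b), $m\int|\dot\Theta_j|\ls\kappa_{ij}$. Also $|\dot\Theta_j|\le C_d$ if $D_{ij}\ge d$. For $j\in\cB$ we use Proposition \ref{crude}. For $j\in\cA$ we replace $V_j-W_j$ by $p_j$, which gives the terms of \eqref{volt} with $Y=\epsilon$. By \eqref{sums}, $\|m\sum_j|\dot\Theta_j|\|_{L^2}\lss\ep r_1^{-2}$. So by \eqref{pj} the replacement costs $\preceq\ep^2r_1^{-2}r_*^{3/2}=\ep^{1.6}$.

(2) The inertial terms of $\varphi^*$, namely $\int_0^t\!\int g\cdot w$, where
\[
g=2(D\varphi^*)a-V_i\cdot\nabla\varphi^*,\qquad|g|\ls|y_i|^{-2}1_{\ep\le|y_i|\le2r_*}.
\]
We let $\cN_i$ be the supremum over $t$ and $\ee$ of their modulus.

(3) The linear terms of $\phi^*\Theta$. We have $\|\Theta\|_{L^2}\ls L$ and $\|\dot\Theta\|_{L^2}\ls r_*^{-2}$. By \eqref{stokeslaw} and the embedding $H^1\subset L^6$, the viscous term is $\preceq\ep^2r_*^{-1/2}$. The term with $\dot\Theta$ is $\ls r_*^{-2}\cdot\ep r_*^{3/2}\cE^{1/2}$, and the transport terms are $\lss\ep r_*^{1/2}\cE^{1/2}$. All are $\preceq\ep^{1.55}$.

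(4) The linear terms of $\hat\varphi$, and $\iint2(D\bar\varphi)b\cdot w$. On $B(X_j,2\ell)$ the quantity $|\nabla\bar\varphi|+|\nabla\hat\varphi|+\ep|\partial_s\hat\varphi|$ is $\ls|X_{ij}|^{-2}$ if $j\ne i$. If $j=i$, it has $L^2_t$ norm $\ls r_*^{-1}$. By \eqref{poinc}, the contribution of these balls is
\[
\lss(Q_i+\ep^3r_*^{-2})^{1/2}\cE^{1/2}\preceq\ep Q_i^{1/2}+\ep^{1.6}.
\]
Each $\rho_j$ contributes $\ls\ep^2\sup|X_{ij}|^{-3/2}\cE^{1/2}\preceq\ep^{9/4}$, by Lemma \ref{geom}(c).

(5) The quadratic and initial terms. Since $|\nabla\varphi|\ls|y_i|^{-2}$, Hardy's inequality bounds the first by $C\cE$. The second is $\lss\ep^2$, because $w(0)$ is bounded and supported in the balls $B(x_j,2\ell)$.

\emph{Step 3: the residual.} Consider first the parts of $b$ other than $b_i:=b^01_{B(X_i,2\ell)}$, and integrate $\partial_tb$ by parts in time. The neighbourhood of $B_j$ contributes $\lss\ep^2\kappa_{ij}+\ep^3\int\mu_j|X_{ij}|^{-2}$; here we use $\|\cL\|_1\lss\ep^3$. By \eqref{mu}, the sum over $j$ is $\preceq\ep^2+\ep Q_i^{1/2}$. Each $\rho_j$ contributes $\lss\ep\kappa_{ij}$, and $\rho_j\ne0$ only if $j\in\cB$.

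On $B(X_i,2\ell)$, the field $\varphi-\varphi^*$ and $\ep$ times its gradient are $\lss1$ in $L^2_tL^\infty_x$. By \eqref{bbounds}, with no integration by parts, this field contributes $\lss\ep^2\|\mu_i\|_{L^2}\lss\ep^2+\ep^{3/2}Q_i^{1/2}$.

For $\varphi^*$ we integrate by parts in time. Up to boundary terms $O(\ell^2)$, we obtain the time integral of
\[
\int b_i\cdot(V_i\cdot\nabla\varphi^*)-\int_{B(X_i,2\ell)}(a\otimes a-\bar u\otimes\bar u):\nabla\varphi^*-\int\nabla\psi:\nabla\varphi^* .
\]
The field $\nabla\varphi^*$ is odd in $y_i$. By Lemma \ref{reduced} and \eqref{bbounds}, the fields $b_i$, $a$ and $\bar u$ are even up to errors $\lss\ep\mu_i$. So the first two terms are $\lss\ep^2\mu_i$, and $\int\mu_i\lss1$. By \eqref{stokeslaw} and the definition of $F_i$, the last integral equals $\ee\cdot[E_i]_i=\ee\cdot\sum_j[\rho_j]_i$. Its time integral is $\ls\ep\sum_{j\in\cB}\kappa_{ij}$.

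Finally, by \eqref{pj}, $\int_0^t(V_i-W_i)=\int_0^tp_i+O(\ep^2)$. Solving the resulting equation for $p_i$ gives the stated inequality for $\epsilon$.

\emph{Step 4: the term $\cN_i$.} We have $\cN_i\ls r_*^{1/2}\int\|w\|_{L^6(B(X_i,2r_*))}ds$, and these balls are disjoint. By H\"older's inequality, $\sum_i\cN_i^2\ls r_*N^{2/3}\cE\preceq\ep^{2.2}$.

Suppose now that $d_i\ge3R$, where $R=\ep^{2/3}$. By Proposition \ref{crude}, we may replace $V_i$ by $W_i$ in $g$, at a cost $\preceq\ep^2$. In the frame of $X_i$ we then have $|\partial_sg|\lss\varpi\ep^{-1}|y|^{-2}$. Let $\Upsilon(s,\cdot)$ be the finite energy solution of the steady Stokes system in $\R^3\setminus B(0,\ep)$, with source $g$ and zero boundary values. Hardy's inequality gives $\|\nabla\Upsilon\|_2\ls r_*^{1/2}$. The decay of exterior Stokes flows gives $|\nabla^l\Upsilon|\ls r_*|y|^{-1-l}$ for $|y|\ge3r_*$. The same bounds hold for $\partial_s\Upsilon$, with an extra factor $L^C\varpi/\ep$. Cut $\Upsilon$ off between the radii $R$ and $2R$, restoring the divergence with Bogovskii's operator. This gives a test field $\tilde\Upsilon$ which vanishes on all the balls.

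Cut $w$ off in the same annulus, remove its rigid motion on $B_i$ with $\cC_{X_i,\ep}$, and use the result in the equation of $\Upsilon$. We find
\[
\Big|\int g\cdot w-\int\nabla w:\nabla\tilde\Upsilon\Big|\ls r_*R^{-1/2}\|w\|_*+(r_*\ep)^{1/2}\big(|V_i-W_i|+\ep|\omega_i|\big).
\]
The last bracket is $\preceq\ep$, by Step 1 of Proposition \ref{crude}.

It remains to bound $\iint\nabla w:\nabla\tilde\Upsilon$, which we do by using $\tilde\Upsilon$ in \eqref{diff}. The boundary and transport terms are $\ls r_*R^{1/2}\cE^{1/2}$. The term with $\partial_s\Upsilon$ is $\lss\ep^{-1}r_*R^{3/2}\cE^{1/2}$. The quadratic term is $\ls\cE$, and the residual is $\lss\ep^{3/2}r_*^{1/2}$. All these are smaller than $r_*R^{-1/2}\ep=\ep^{47/30}\le\ep^{1.55}$.
\end{proof}

\section{Comparing two solutions}\label{sec7}

\subsection{Stability of the reduced system}
We compare a good solution with a primed family of one of two kinds.
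\begin{itemize}
\item[(A)] The guides: $Z_j'=\tilde Z_j$, $W_j'=\tilde V_j$, $F_j'=U(\tilde X_j)-\tilde V_j$ and $\bar u'=U$.
\item[(B)] Another good solution with $|Z_j-Z_j'|\ls\delta$, except that the velocities of marked balls may differ during a time $\le\ep^{0.54}$. In this case $D_{ij}$ is the smaller of its two values, and a pair is close if it is close in either solution.
\end{itemize}
Put
\[
Y_j(t)=\sup_{s\le t}|X_j-X_j'|+\int_0^t\big(|V_j-V_j'|+|F_j-F_j'|\big).
\]

\begin{lem}\label{comp}
We have $|[\bar u]_i-[\bar u']_i'|\le\alpha_i|X_i-X_i'|+\beta_i$, where $\int\alpha_i\ls1$ and $\iota_i(t)=\int_0^t\beta_i$ satisfies
\[
\iota\le e+\cK Y .
\]
In case {\rm(A)}, $e_i\lss(\La\ep)^{1/2}$. In case {\rm(B)}, $e_i\lss\La^7\ep$, and $e_i=0$ if $i$ is in no close pair.
\end{lem}

\begin{proof}
Write $\bar u'=G_0'+\sum_{j\ge1}G_j'-\xi$, with $\xi=0$ in case (B). Call $j\ne i$ \emph{exceptional} if $D_{ij}\le C\delta$ in case (A), with $C$ large, and if $\{i,j\}$ is close in case (B). For exceptional $j$ we bound $[G_j]_i$ and $[G_j']_i'$ separately. By Lemma \ref{geom}, their total time integral is $\lss\La^2\ep(\La^3\ep)^{-1/2}$ in case (A), and $\lss\La^7\ep$ in case (B).

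For the other $j\ne i$, \eqref{Gamma} gives
\[
\big|[G_j]_i-[G_j']_i'\big|\ls\ep\int_0^t\frac{|F_j-F_j'|(s)\,ds}{(\jb{X_{ij}(s)}+\sqrt{t-s})^3}+\ep\big(\jb{X_{ij}}^{-2}+\jb{X_{ij}'}^{-2}\big)\big(|X_i-X_i'|+Y_j\big).
\]
The coefficient of $|X_i-X_i'|$ goes into $\alpha_i$. The rest has time integral $\ls\kappa_{ij}Y_j$, and is pointwise $\le C_d\ep Y_j$ if $D_{ij}\ge d$. For $j=i$, the kernel involves only the increments $X_i(t)-X_i(s)$. So the time integral of the difference is $\ls(\ep/\ell+\ep L)Y_i=o(1)Y_i$.

Since $G_0'$ is Lipschitz, it remains to bound $G_0-G_0'$ along the curves $x(s)=X_i(s)+y$ with $|y|=\ep$, and to bound $\xi$. Put
\[
\{g\}(t)=\int_0^t\!\!\int|g(s,x)|\,|x-x(s)|^{-2}dx\,ds .
\]
The kernel bounds and \eqref{kernel} give
\[
\int_0^t|G_0-G_0'|(s,x(s))\,ds\ls\{\bar u-\bar u'\}(t),\qquad\{G_0-G_0'\}(t)\ls\int_0^t\frac{\{\bar u-\bar u'\}(s)}{\sqrt{t-s}}\,ds .
\]
By Gronwall's lemma, $\{\bar u-\bar u'\}\ls\{\xi\}+\sum_{j\ge1}\{G_j-G_j'\}$. An exceptional $j$ contributes $\ls\ep L$. For every $j$, by \eqref{kernel} again,
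\[
\{G_j-G_j'\}(t)\ls\ep\int_0^t\Big(\frac{|F_j-F_j'|+Y_j}{\jb{X_{ij}}}+\frac{Y_j}{\jb{X_i-X_j'}}\Big)ds .
\]
For $j=i$ this is $o(1)Y_i$. For the other nonexceptional $j$ it is $\ls\kappa_{ij}Y_j$. Indeed, the two denominators are comparable if $D_{ij}\ge C\delta$, and otherwise we use the last bound in Lemma \ref{geom}(b); the short time excluded in (B) adds at most $\ep^{0.54}\ls\kappa_{ij}$. If $D_{ij}\ge d$, performing the time integrals in the other order gives the bound $C_d\ep\int_0^t(t-s)^{-1/2}Y_j(s)\,ds$.

In case (A), Duhamel's formula for $U$ gives $\sum_j\mathbb E\hat G_j=U-G_0'+O(\ell)$. Changing $2K$ of the truncated fields costs $\lss\ep^{1/2}$. So typicality implies
\begin{equation}\label{xi}
|\xi(t,x)|\le L^C\ep^{1/2}+\sum_{j:|x-\tilde X_j|\le2\ep^{1/2}}|G_j'(t,x)| .
\end{equation}
By Lemma \ref{geom}(a), $\{\xi\}\lss\ep^{1/2}$. In $[\xi]_i'$, the indices $j\ne i$ in the sum are exceptional. For $j=i$, we freeze the position and the force on each smooth piece of the guide and use \eqref{Gamma}. Since $\Psi$ vanishes on the sphere, this term has time integral $\lss\ep$.
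\end{proof}

Put $\hat Z_j=(X_j,W_j)$. At free times, $\dot X_j=W_j+(V_j-W_j)$ and $\dot W_j=[\bar u]_j-W_j$. Let $s,s'\le t$ lie in one interval of times which are free in both families. Gronwall's lemma, run in either direction, gives
\begin{equation}\label{ode}
|\hat Z_j-\hat Z_j'|(s)\ls|\hat Z_j-\hat Z_j'|(s')+\iota_j(t)+\int_0^t\big(|V_j-W_j|+|V_j'-W_j'|\big).
\end{equation}
The increase of $Y_j$ on that interval obeys the same bound. In case (A) there is a further term $O(\ep)$.

\begin{prop}\label{mf}
A good solution satisfies $|Z_i-\tilde Z_i|\le\delta/2$ at free times, $\|\bar u-U\|_\infty=o(1)$, and $\sup_t\|u-U\|_2\lss\delta$.
\end{prop}

\begin{proof}
An encounter adds $O_\theta(\ep)$ to $Y_j$, and the guide restarts from the true state. So \eqref{ode} and Proposition \ref{crude} give $Y_j+|Z_j-\tilde Z_j|\ls\iota_j+r_0$. Lemma \ref{comp}, in $\ell^\infty$, gives $\iota_j\lss(\La\ep)^{1/2}\ll\delta$.

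Split the integrals defining $\sum_{j\ge1}(G_j-G_j')$ at $t-s=\ep^{1/2}$. By Lemma \ref{geom}(a), the older part is $\lss\max_jY_j$. In the recent part, bound each field by $C\ep\min(\jb{y_j}^{-1},\ep^{1/2}|y_j|^{-3})$. The terms with $|y_j|\ge\ep^{1/3}$ sum to $\lss\ep^{1/2}$. The other terms, and the sum in \eqref{xi}, are $O(1/L)$ in $L^\infty$ and $\lss\ep^{2/3}$ in $L^2$. Finally,
\[
\|G_0-G_0'\|_p\ls\int_0^t(t-s)^{-1/2}\|\bar u-U\|_p\,ds\qquad(p=2,\infty).
\]
We conclude by Gronwall's lemma and $\|w\|_2+\|b\|_2\preceq\ep$.
\end{proof}

\subsection{Two solutions with the same history}
Put $\eta_p=\La^{C_1p}\ep^{0.55}$ for $0\le p\le K+2$, where $C_1$ is fixed in the next proof. All these numbers are $\ep^{0.55-o(1)}$. For each $p$, partition the parameter space $[0,T]\times\partial B(0,10)\times\bar B(0,2M)$ into $\ls\eta_p^{-6}$ product cells of side about $\eta_p$.

A \emph{history} $\fh$ of length $n\le K+1$ is a list of disjoint pairs $j_p<k_p$ with a cell of size $\eta_p$ for each, $1\le p\le n$. We require that the time intervals of the cells contain a nondecreasing sequence. If $s_p$ is the left end of the $p$-th interval, then $(s_p,s_p+2\eta_p)$ is the \emph{window} of $j_p$ and $k_p$. From now on, the marked balls are those listed in $\fh$. A solution \emph{follows $\fh$ until $t$} if:
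\begin{itemize}
\item it is good on some $[0,\tau]$ with $\tau\ge t$;
\item its first $n$ encounters start in $[0,\tau]$, and have the pairs and cells of $\fh$;
\item no other encounter starts before $t$.
\end{itemize}

Let $J$ be a set of at most three unmarked indices. Give each $j\in J$ a \emph{parent} $k(j)\ne j$, so that no cycle is formed, and a time $t_j\le t$. If the parent is marked, $t_j$ must lie outside its window.

\begin{prop}\label{two}
Let two solutions follow $\fh$ until $t$. Suppose that $\varsigma_i:=|z_i-z_i'|\le\ep^3$ for $i\notin J\cup\{j_1,\dots,j_n\}$.
\begin{enumerate}
\item[(i)] Let $r_0\le r\le\delta$, with $r\ge\eta_{n+1}$ if some parent is marked. Suppose that $|Z_{jk(j)}-Z_{jk(j)}'|(t_j)\ls r$ for all $j\in J$. Then $\sup_{[0,t]}|Z_i-Z_i'|\ls r$ for every unmarked $i$.
\item[(ii)] Suppose moreover that $J=\{j\}$, that $k=k(j)$ is unmarked, that $t_j=t$ and $r=r_0$, and that $|X_{jk}(t)|,|X_{jk}'(t)|<r_0$. With $t'=(t-\ep^{0.6})_+$, we have
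\[
\varsigma_j\ls|\hat Z_{jk}-\hat Z_{jk}'|(t')+\ep\eta_{n+1}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) We work up to time $\max(t,s_1,\dots,s_n)$. At time $s_p$, the relative states $Z_{j_pk_p}$ of the two solutions differ by $O(\eta_p)$. By (G2), it follows that $\varsigma_{j_p}\ls\delta$. By Proposition \ref{crude} and the Lipschitz continuity of $S$, the outgoing guides also differ by $O(\delta)$. Going from parents to children, we get $\varsigma_j\ls\delta$ on $J$. So we are in case (B).

Let $x$ be the largest $\iota_i$ among unmarked balls, let $x^\sharp$ be the largest among marked balls, and let $\varsigma=\max_J\varsigma_j$. For unmarked $i$, \eqref{ode} gives
\[
Y_i+\sup|Z_i-Z_i'|\ls\varsigma_i+\iota_i+r_0 .
\]
For a marked pair, apply \eqref{ode} forwards to $k_p$, and backwards from $s_p$ to $j_p$. The window adds $O(\eta_p)$ to $Y$, and Proposition \ref{crude} carries the estimate across it. So for marked $i$, both $Y_i$ and the difference $|Z_i-Z_i'|$ outside the window are at most $y:=C_\theta\eta_n+Cx^\sharp$.

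Each entry of $\cK$ is $o(1)$. By Lemma \ref{geom}(c), the entries between a marked and an unmarked ball are $\preceq\ep^{1/2}$. Lemma \ref{comp} gives
\[
x\le\tfrac12x+o(1)\varsigma+\La^C\ep^{1/2}y+Cr_0,\qquad x^\sharp\ls x+o(1)(\varsigma+y)+r_0 .
\]
Since $\La^C\ep^{1/2}\eta_n\ll\ep$, we obtain $x\ls o(1)\varsigma+r_0$ and $y\ls C_\theta\eta_n+o(1)\varsigma$. Now apply \eqref{ode} backwards from $t_j$, going from parents to children. This gives $\varsigma\ls r+o(1)\varsigma$, and (i) follows.

(ii) We may assume $t'>0$, and we work on $[0,t']$. By (G4), $|V_{jk}(t)|\gtrsim\La^{-7}$. By (G2), (G6) and the choice of $t_0$, we have on $[0,t']$, in both solutions,
\[
|X_{jk}|\succeq\ep^{0.6},\qquad\kappa_{jk}\preceq\ep^{0.4}.
\]
The pair is close on $[0,t]$, so Lemma \ref{geom}(c) applies to it. In particular, $d_j,d_k\ge3\ep^{2/3}$ on $[0,t']$.

Let $\cB$ consist of the marked balls and of the pairs which are tight on $[0,t']$ in the first solution. Let $\cA$ be its complement, so that $j,k\in\cA$. By (i), the two values of $D_{il}$ differ by $O(r_0)$ for unmarked $i,l$. So Proposition \ref{fine} applies to both solutions with this splitting, and the bounds of Lemma \ref{geom}(c) hold in both. The proof of (i) gives $Y_l\lss\eta_n$ for marked $l$, and $Y_l\ls r_0$ for the other $l\in\cB$.

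For $i\in\cA$ put $x_i=\iota_i+\epsilon_i+\epsilon_i'$, so that $Y_i\ls\varsigma_i+x_i$. Lemma \ref{comp} and Proposition \ref{fine} give, on $\cA$,
\[
x_i\le e_i+\cK_{ij}\varsigma_j+\sum_{l\in\cA}\cK_{il}x_l,
\]
where
\[
e_i\preceq\ep^{1.55}+\cN_i+\cN_i'+\ep Q_i^{1/2}+\ep\sum_{l\in\cB}\kappa_{il}+\eta_n\sum_{l\ \rm marked}\kappa_{il}.
\]
We estimate these terms with (G5), \eqref{rows} and Lemma \ref{geom}(c). We have $\kappa_{il}\ls\ep^{1/8}$ for $i\in\cA$, so $\sum_\cA Q_i\preceq\ep^{1/8}$. The set $\cB$ has $\preceq\ep^{-1/4}$ elements. The column of $\kappa$ indexed by $l\in\cB$ has norm $\preceq\ep^{3/8}$ in $\ell^2(\cA)$, and $\preceq\ep^{1/2}$ if $l$ is marked. Hence
\[
\|e\|_{\ell^2(\cA)}\preceq\ep^{1.05}+\ep^{1.1}+\ep^{17/16}+\ep^{9/8}+\ep^{1/2}\eta_n\preceq\ep^{1/2}\eta_n,
\]
and so $\|x\|_{\ell^2(\cA)}\preceq\ep^{1/2}\eta_n+\varsigma_j$.

For $i\in\{j,k\}$ we have $Q_i\preceq\ep^{1.2}$. Moreover $\kappa_{il}\preceq\ep^{7/8}$ for $l\in\cB$, and $\kappa_{il}\preceq\ep$ for marked $l$. Hence
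\[
e_j+e_k\preceq\ep^{1.55}+\ep^{1.6}+\ep^{13/8}+\ep\eta_n\preceq\ep\eta_n .
\]
Outside the columns $j,k$, the rows $j$ and $k$ of $\cK$ have $\ell^2$ norm $\preceq\ep^{1/2}$. It follows that
\[
x_j+x_k\le\La^{C_1}\ep\eta_n+o(1)\varsigma_j
\]
for a constant $C_1$ independent of $n$ and $\theta$. This fixes $C_1$. We conclude by applying \eqref{ode} forwards to $k$ and backwards to $j$.
\end{proof}

\section{Passing to the limit}\label{sec8}

\subsection{Probability of a history}
Partition $\T^3\times\R^3$ into cubes of diameter about $\ep^3/2$. The \emph{probability of a property of solutions} will mean the $f_0^{\otimes N}$-measure of the union of those products of cubes which contain the data of at least one weak solution with that property. This covers all weak solutions at once, and no question of measurability arises. For a history of length $n$, put
\[
\mathsf p(\fh)=\prod_{p=1}^nC_2\,\ep^2\eta_p^6,
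\]
where $C_2$ is a large constant independent of $\theta$.

\begin{lem}\label{prob}
Conditionally on the $z_i$ with $i\notin J\cup\{j_1,\dots,j_n\}$, the following hold.
\begin{enumerate}
\item[(a)] The probability of following $\fh$ until time $0$ is at most $\mathsf p(\fh)$.
\item[(b)] Let $R_j\ge r_0$, with $R_j\ge\eta_{n+1}$ if $k(j)$ is marked. The probability of following $\fh$ until $t$, with each $Z_{jk(j)}(t_j)$ in a given ball of radius $R_j$, is $\ls\mathsf p(\fh)\prod_{j\in J}R_j^6$.
\item[(c)] Let $J=\{j\}$ and let $k$ be unmarked. The probability of following $\fh$ until $t$, with $|X_{jk}(t)|<r_0$ and with $X_{jk}(t)$, $V_{jk}(t)$ in given balls of radii $\ep\eta_{n+1}$, $\eta_{n+1}$, is $\ls\mathsf p(\fh)\,\ep^3\eta_{n+1}^6$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction on $n$; (a) is trivial for $n=0$. Assume (a) for $\fh$. Let $\Sigma$ be the set of values of $(z_j)_{j\in J}$ for which the event in (b) or (c) occurs for some value of $(z_{j_p})_p$. Since (a) holds for each fixed $(z_j)_{j\in J}$ and $f_0$ is bounded, it suffices to bound the volume of $\Sigma$.

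For (b), we may assume $R_j\le\delta$, by subdividing the balls. By Proposition \ref{two}(i), $\Sigma$ has diameter $\ls\max_jR_j$. Fix the cube of the $z_j$ with the largest radius, remove $j$ from $J$, and repeat. Fubini's theorem gives $|\Sigma|\ls\prod_jR_j^6$.

For (c), write $\eta=\eta_{n+1}$ and cover the velocity ball by $\ls(\eta/r_0)^3$ balls of radius $r_0$. Consider two solutions with $V_{jk}(t)$ in the same small ball. By Proposition \ref{two}(i), $|V_{jk}-V_{jk}'|\ls r_0$ on $[0,t]$. Since $r_0\ep^{0.6}\ll\ep\eta$, the vector $\hat Z_{jk}(t')$ ranges in a product of balls of radii $C\ep\eta$ and $Cr_0$. Cover this product by $\ls(r_0/\ep\eta)^3$ balls of radius $\ep\eta$. By Proposition \ref{two}(ii), each of them corresponds to a set of $z_j$ of diameter $\ls\ep\eta$. So $|\Sigma|\ls\ep^3\eta^6$.

Finally, suppose that the next encounter has its parameters in a given cell of size $\eta$. Apply (c) at the last time not after $s^-$ of a grid of step $\ep\eta$. There are $\ls1/\ep$ possible times, and this gives (a) for length $n+1$.
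\end{proof}

Each encounter has at most $N^2$ choices of a pair, and the times are ordered. Therefore
\begin{equation}\label{total}
\sum_{\fh\text{ of length }n}\mathsf p(\fh)\le\frac{C^n}{n!},\qquad\sum_\fh\mathsf p(\fh)\ls1,
\end{equation}
with constants independent of $\theta$.

\subsection{The a priori bounds are not attained}
Below we exclude several events. Each has the form: for some $\tau$, some solution which is good on $[0,\tau]$ has a stated property. Its history includes the encounters which start at $\tau$. If an encounter ends at $\tau$, we now count $\tau$ as a free time. We always sum over histories by \eqref{total}.

\emph{The encounters.} The probability of $K+1$ encounters with disjoint pairs is at most $C^{K+1}/(K+1)!\to0$. Consider the first irregular encounter. Regularity depends only on the parameters and on the $z_{k_p}$. If it fails at one point of a product of cells, then it fails on the whole product with slightly larger thresholds. By Lemma \ref{prob}(a), we may therefore compute as if the parameters of this encounter had a bounded density and were independent of the $z_{k_p}$.

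Condition (R1) fails with a probability whose upper limit in $N$ tends to $0$ with $\theta$. Condition (R2) fails with probability $O_\theta(\ep^{1/25})$, by Lemma \ref{return}. For the outgoing pair we use that $S$ maps Lebesgue measure on the set \eqref{R1} to a measure with bounded density; this follows from its homogeneity and rotation invariance. Each nominal state is a translate of $\bar Z_{k_p}(s^-)$, which has a bounded density. So (R3) fails with probability $\ls K\La^{-2}$.

A marked ball cannot have an encounter with a third ball, by (G3). After a regular encounter, the two balls stay within $O(\delta)$ of the outgoing nominal characteristics; before it, they stay within $O(\delta)$ of the incoming ones. By (R2), their distance is at most $\ep^{1/4}$ only within a time $O_\theta(\ep^{1/4})$ of the encounter. During that time their relative velocity is almost constant on each side of the encounter. So they have no second encounter, and they satisfy (G4) and (G6) strictly.

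\emph{Condition {\rm(G3)}.} Suppose that $D_{jk}\le R$, where $R\ge r_0$ and $j,k$ are unmarked. By Proposition \ref{crude}, $Z_{jk}$ lies in the set \eqref{vol}, with $r=R$, at some time of a grid of step $R$. In Lemma \ref{prob}(b), such a constraint therefore costs a factor $\ls LR^2$.

The same is true if $k$ is marked and $R\ge\ep^{1/2}/\La$. Indeed, if the relevant time is within $R$ of the window, we use the left end of the window instead. The set \eqref{vol} may then have to be translated by the jump of $V_k$, which $\fh$ determines up to $o(R)$.

We sum over the indices and over dyadic radii. Each of the following events has probability $\lss\La^{-2}$:
\begin{itemize}
\item[(E1)] $D_{jk}\le\ep^{1/2}/\La$ for some unmarked $j$ and marked $k$;
\item[(E2)] (E1) fails, and $D_{ij}^+D_{jk}\le\ep/\La$ for some unmarked $i,j$ and marked $k$;
\item[(E3)] an inequality in (G3) is not strict for some unmarked indices.
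\end{itemize}
For example, the bound for the second inequality in (E3) is $L^CN^4(\ep^2/\La)^2$.

Outside these events, (G3) is strict for all indices. To see this, give each pair the weight $D^+/\ep^{1/2}$, which is at least $\La^{10}\ep^{1/2}$. We need the product of the weights along a path of two or three edges to exceed $\ep^{1/2}/\La$. An edge between a marked and an unmarked ball has weight more than $1/\La$. By (R3), an edge between balls of different encounters has weight $\gtrsim\La^{-2}\ep^{-1/2}$. So the claim is clear if at most one edge is of neither kind.

The remaining paths through a marked ball have three edges, and exactly one of them is of one of these two kinds. If it joins two encounters, the claim is again clear. Otherwise it is adjacent to an edge between unmarked balls, and the failure of (E2) gives the claim.

\emph{Condition {\rm(G4)}.} By what precedes, only unmarked pairs need to be considered. Suppose that $|Z_{ij}|\le\La^{-7}$ and $|X_{ij}||Z_{ij}|\le\La^3\ep$ at some time. Then $|Z_{ij}|\ls\nu$ and $|X_{ij}|\ls R:=\La^3\ep/\nu$ for some dyadic $\nu\in[(\La^3\ep)^{1/2},\La^{-7}]$. Note that $r_0\le R\le\nu$. Using time steps $R$, the probability is
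\[
\ls N^2\sum_\nu R^2\nu^3\ls\La^6\La^{-7}.
\]

\emph{Condition {\rm(G5)}.} By \eqref{rows}, (E1), (R3) and \eqref{R1}, the pairs containing a marked ball contribute $\lss1$ to both sums. For an unmarked pair, $D_{ij}\le R$ has probability $\ls LR^2$ when $R\ge r_0$. At a fixed time, $|X_{ij}|\le R$ has probability $\ls R^3$ for all $R\ge\ep$; this follows from Lemma \ref{prob}(b) when $R\ge r_0$, and from Lemma \ref{prob}(c) when $R<r_0$. Replace each term by its supremum over all solutions, and the time integral by a sum of step $\ep$. The resulting sums have expectation $\lss1$. So both sums in (G5) are at most $\La/2$, outside an event of probability $\lss1/\La$.

\emph{Condition {\rm(G6)}.} Suppose that an unmarked pair has $|X_{jk}(s)|\le r_0$ and $|X_{jk}(s')|\le\ep^{1/4}$, with $|s-s'|\ge t_0$. Let $t$ be the last time not after $s$ of a grid of step $r_0$. Then $|X_{jk}(t)|\ls r_0$. By (G2), the characteristics through $\bar Z_k(t)$ and $\bar Z_k(t)+(0,V_{jk}(t))$ are $C\ep^{1/4}$-returning. Apply Lemma \ref{prob}(b) for fixed $z_k$, and then Lemma \ref{return}. The probability is $\ls N^2r_0^2\ep^{1/20}\to0$.

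\subsection{Proof of Theorem \ref{main}}
At time $0$, the bound in Lemma \ref{prob}(b) holds by independence alone. So the same counts show that, with probability tending to one, the data are typical and (G1)--(G6) hold for $\tau=0$.

Take such data outside the events excluded above, and take any weak solution on $[0,T']$. The set of $\tau$ for which it is good on $[0,\tau]$ is a closed interval. At its right end, the bounds on the duration and on $h$ in (G1), and the bounds in (G2), are strict by Propositions \ref{crude} and \ref{mf}. An encounter starting at that time is regular, involves a new pair, and keeps the total at most $K$. The conditions (G3)--(G6) are strict by the previous subsection. The reduced system can be continued, since $\bar u$ is bounded. By continuity, the right end is $T'$.

Now (i) follows from (G1), and (ii) and (iii) follow from (G2) and Proposition \ref{mf}, because $L^C\delta=N^{-1/2+o(1)}$. The Wasserstein bound follows from (iii), since the flow of the characteristics is Lipschitz and transports $f_0$ to $f(t)$. The upper limit in $N$ of the excluded probability tends to $0$ with $\theta$. We define $\mathcal G_N$ by letting $\theta=\theta_N$ tend to $0$ slowly enough. \qed

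\section{Appendix}

\subsection{Proof of Lemma \ref{lub}}
In the gap, put
\[
g_1=\frac{3y_3}{2H}-\frac{2y_3^3}{H^3},\qquad g_2=\frac{y_3^2}{2H}+\frac H8 .
\]
On the two balls, put $g_1=\pm\frac12$ and $g_2=|y_3|/2$. The values and the first derivatives agree on the spheres. In the region $|y'|\ge\frac14$ the balls are uniformly separated. There we glue these functions, by a partition of unity, to smooth functions which take the same values near the balls and are supported in $B(0,8)$. We preserve the axial symmetry and the parity in $y_3$. Define
\[
\cL_q[\sigma]=\curl\big(\tfrac12(\sigma\cdot n)\,g_1\,n\times y+g_2\,\sigma\times n\big).
\]
This field is odd and equals $\pm\sigma/2$ on the balls.

In the gap, $H\asymp h+|y'|^2$. A derivative in $y'$ costs a factor $H^{-1/2}$, and a derivative in $y_3$ or $h$ costs a factor $H^{-1}$. For $\sigma=n$, the transverse component is $\cL'=-\frac12y'\partial_3g_1=O(H^{-1/2})$, and the axial component $\cL_3$ is $O(1)$. For $\sigma\perp n$, they are $\cL'=\sigma y_3/H$ and $\cL_3=O(H^{1/2})$. This proves (a).

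On a segment across the gap,
\[
\int|\varphi|^2dy_3\ls H\sup_{\rm ball}|\varphi|^2+H^2\int|\partial_3\varphi|^2dy_3 .
\]
Since $\int H^{-1/2}dy'\ls1$ and $\int H^{-1}dy'\ls\log(2+1/h)$, this proves (d) for $p=0,2$. The case $p=1$ follows by the Cauchy--Schwarz inequality.

Define $\cR$ as the Gram matrix $\int\nabla\cL_q[\cdot]:\nabla\cL_q[\cdot]$, multiplied by $\vartheta(2h)$. It has the stated form by symmetry. Its singular part comes from $\partial_3\cL'$, and for $h\le\frac12$,
\[
R_\parallel=\int\frac{3|y'|^2}{H^3}dy'+O\Big(\log\frac1h\Big)=\frac{3\pi}{2h}+O\Big(\log\frac1h\Big),\qquad R_\perp=\int\frac{dy'}H+O(1).
\]
This proves (c), and the last assertion of (b).

For $\sigma=n$ we have $\partial_3^2\cL'=6y'/H^3=\nabla'p_0$ for a radial function $p_0(y')$. Let $p$ be $p_0+\partial_3\cL_3$, cut off outside the gap. For $\sigma\perp n$, let $p=0$. In both cases $|{-\Delta\cL_q}+\nabla p|\ls H^{-3/2}$ in the fluid. By (d), it follows that
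\begin{equation}\label{orth}
\Big|\int\nabla\cL_q[\sigma]:\nabla\varphi_0\Big|\ls|\sigma|\,\|\nabla\varphi_0\|_2
\end{equation}
for every solenoidal $\varphi_0$ which vanishes on both balls.

To prove (b), replace $\varphi$ by its odd part and subtract the rotation $\frac12(\Xi_++\Xi_-)\times y$. This changes neither the integral nor the slip. Then $\varphi=\cL_q[\sigma[\varphi]]+\varphi_0$, with $\varphi_0=0$ on the balls. Multiplying the gradient of this identity by $\nabla\varphi_0$ and using \eqref{orth} gives $\|\nabla\varphi_0\|_2\ls\|\varphi\|_{H^1}$. A second application of \eqref{orth} gives (b). \qed

\subsection{Proof of Lemma \ref{return}}
Put $g_s(v)=X(s;t,x,v)$. This map is $C^2$ in $v$ and Lipschitz in $s$. So the measure to be estimated is at most $C/r$ times the measure of
\[
\big\{(s,v,v'):|s-t|\ge t_0/4,\ |g_s(v)-g_s(v')|\le Cr\big\}.
\]
Let $\lambda=r^{1/5}$, and consider the second singular value of $\partial_vg_s(v)$.

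Where it is at least $\lambda$, fix $(s,v')$ and cover the range of $v$ by $\ls\lambda^{-3}$ balls of radius $c\lambda$. In each ball, $g_s$ multiplies distances by at least $\lambda/2$ along a family of parallel planes. So this part has measure $\ls\lambda^{-3}\cdot\lambda(r/\lambda)^2=r^2\lambda^{-4}$.

Suppose that it is less than $\lambda$ at two times $s,s'$, for the same $v$. Two planes in $\R^3$ share a line, so there is a unit vector $\ee$ for which $\mathcal J=\partial_vg_\cdot(v)\ee$ is at most $\lambda$ at both times. Now $\ddot{\mathcal J}=(\mathcal J\cdot\nabla)U-\dot{\mathcal J}$, so $|\mathcal J|+|\dot{\mathcal J}|\gtrsim1$ and $|\ddot{\mathcal J}|\ls1$. Hence either $|s-s'|\ls\lambda$ or $|s-s'|\gtrsim1$. For each $v$, these times therefore have measure $\ls\lambda$. By \eqref{H} and compactness, $|\partial_vg_s|\gtrsim1$ for $|s-t|\ge t_0/4$. So for fixed $(s,v)$ the admissible $v'$ have measure $\ls r$, and this part has measure $\ls\lambda r$.

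The total is $\ls r\lambda^{-4}+\lambda\ls r^{1/5}$. \qed

\end{document}
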